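\documentclass[a4paper]{amsart}

\usepackage[OT2,T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Ad}{\mathbf{A}_k}
\newcommand{\x}{\mathbf{x}}
\newcommand{\tto}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
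\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}

\title{Linear spaces on intersections of two quadrics \\ and Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\P^{N-1}$ be a smooth intersection of two quadrics over a number field $k$, and let $F$ be its variety of $(s-1)$-planes, with $N\geq 2s+3$. Assuming that hyperelliptic Jacobians over $k$ have finite Tate--Shafarevich groups, we prove Colliot-Thélène's conjecture for $F$: the rational points are dense in the Brauer--Manin set. For this, we cover $F$ by Kummer varieties of large dimension. We then prescribe the Cassels--Tate pairing on a single quadratic twist. As a special case, under the same assumption, the Brauer--Manin obstruction is the only one on every quartic del Pezzo surface.
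\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $X\subset\P^{N-1}_k$ be a smooth complete intersection of two quadrics. For $s\geq1$, let $F_s(X)$ be the variety of $(s-1)$-planes in $X$. If $N\geq 2s+2$, it is smooth, projective and geometrically connected, of dimension $s(N-2s-1)$ \cite{reid,ji_suzuki}. For $N=2s+2$ it is a torsor under a hyperelliptic Jacobian. For $N\geq 2s+3$ it is a Fano variety, and a conjecture of Colliot-Thélène predicts that its rational points are dense in its Brauer--Manin set. The first case, $s=1$ and $N=5$, is the conjecture of Colliot-Thélène and Sansuc on quartic del Pezzo surfaces.

Most of the known results concern $s=1$. Colliot-Thélène, Sansuc and Swinnerton-Dyer \cite{ctssd} prove the Hasse principle for $N\geq 9$, Heath-Brown \cite{heathbrown} proves it for $N=8$, and the preprint \cite{p6} treats $N=7$. For $N=5$, Salberger and Skorobogatov \cite{salberger_skorobogatov} prove the conjecture when $X(k)\neq\emptyset$. The existence of a first point is much harder. Wittenberg \cite{wittenberg} obtains it for sufficiently general surfaces, assuming Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. Morgan and Skorobogatov \cite{morgan_skorobogatov} assume only the latter, over all finite extensions of $k$. They prove the Hasse principle for $N\geq6$, and for the surfaces with trivial Brauer group whose characteristic polynomial is irreducible or completely split. They also announce work of Lyczak and Morgan on some surfaces with nontrivial Brauer group. Certain special families over $\mathbb{Q}$ are treated unconditionally in \cite{ct_skorobogatov}.

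For $s\geq2$, the conjecture is discussed by Ji and Suzuki \cite{ji_suzuki} and by Browning, Chan and Rome \cite{browning_chan_rome}. The latter obtain unconditional results for lines when $N$ is large enough.

In this paper we treat all $s$ and all $N\geq 2s+3$, with no condition on the Galois action or on the Brauer group.

\begin{thmx}\label{th:main}
Assume that $\Sha(A)[2^\infty]$ is finite for the Jacobian $A$ of every hyperelliptic curve over $k$. Let $N\geq 2s+3$ and $F=F_s(X)$. Then $F(k)$ is dense in $F(\Ad)^{\Br}$. If $N\geq 2s+4$, then $F$ satisfies the Hasse principle and weak approximation.
\end{thmx}

In particular, this assumption implies the conjecture of Colliot-Thélène and Sansuc for every quartic del Pezzo surface over $k$. In that case only curves of genus $52$ are needed.

The essential case is $N=2s+3$, and it rests on the following construction. Let $f$ be the characteristic polynomial of the pencil defining $X$. We add to this pencil an auxiliary one, whose discriminant is a polynomial $h$ of large odd degree. The maximal linear spaces of the sum form a torsor $Y$ under the Jacobian of $y^2=f(t)h(t)$. The Kummer variety of $Y$ maps rationally to $F$, and the images cover $F$ as $h$ varies. When $s=1$ and $h$ is linear, these are the Kummer surfaces of \cite{morgan_skorobogatov}. A large degree leaves room to plant classes in the Selmer group, and these make up for the arbitrary Galois group of $f$. We obtain two unconditional statements.

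\begin{thmx}\label{th:divisible}
Let $N=2s+3$ and suppose that $F(\Ad)^{\Br}\neq\emptyset$. Then either $F(k)\neq\emptyset$, or there is a rational map $Y\tto F$, where $Y$ is a torsor under a hyperelliptic Jacobian $A$ over $k$ whose class lies in the maximal divisible subgroup of $\Sha(A)[2^\infty]$. The dimension of $A$ depends only on $s$.
\end{thmx}

The second one extends the theorem of Salberger and Skorobogatov to all $s$.

\begin{thmx}\label{th:approx}
Let $N=2s+3$ and suppose that $F(k)\neq\emptyset$. Then $F(k)$ is dense in $F(\Ad)^{\Br}$.
\end{thmx}

Our main tool is Swinnerton-Dyer's method for Kummer varieties, developed in \cite{skorobogatov_sd,harpaz_skorobogatov} and related to the twisting arguments of Mazur and Rubin \cite{mazur_rubin}. The variation of the Cassels--Tate pairing under twisting was studied by Smith \cite{smith}, Harpaz \cite{harpaz} and Morgan \cite{morgan}. From \cite{morgan} we take the idea of prescribing this pairing by means of commutators, without first making the Selmer group small. There the $2$-torsion is a simple Galois module, which is never the case here. Our interpolation of polynomials follows Salberger's method for zero-cycles on conic bundles \cite{salberger}.

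\begin{notation}
We write $G=\Gal(\bar k/k)$. A point of $F_s(X)$ is regarded as a vector space of dimension $s$. Hilbert symbols and all other pairings of exponent $2$ take values in $\F_2$.
\end{notation}

\section{Pencils of quadrics and $2$-descent}\label{sec:prelim}

We collect here the facts that we need. References for the geometry are \cite{reid,wang}. Let $X$ be defined by the pencil $Q_t=Q_0+tQ_\infty$ on a vector space $U$, with $Q_\infty$ nondegenerate. Let $f$ be the monic polynomial proportional to $\det Q_t$. Smoothness of $X$ means that $f$ is separable. We write $\Delta$ for its set of roots, $K=k[t]/(f)=K_1\times\dots\times K_r$ with each $K_i$ a field, and $\theta\in K$ for the class of $t$.

\subsection{An odd number of variables}\label{sec:odd}
Let $N=d=2s+3$. We can identify $U$ with $K$ so that
$$Q_t(z)=\Tr_{K/k}\big(\delta\,(t-\theta)z^2/f'(\theta)\big),\qquad \delta=(\delta_i)\in K^*.$$
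Since $d$ is odd, we may rescale the pencil so that $\Nm(\delta)$ is a square. Then $\delta$ is the signed discriminant of the nondegenerate part of $Q_\theta$.

Fix a square root of $\Nm(\delta)$ in $k$, and let $\Omega$ be the set of square roots $\omega\in K\otimes\bar k$ of $\delta$ having this norm. The $2^{d-1}$ points of $F_{s+1}(X)(\bar k)$ are the spaces
$$\Pi_\omega=\omega^{-1}\langle 1,\theta,\dots,\theta^s\rangle,\qquad\omega\in\Omega .$$
Let $V$ be the $G$-module of even subsets of $\Delta$, with the pairing $\langle I,J\rangle=|I\cap J|$ mod $2$. It acts on $K\otimes\bar k$ by sign changes. We have
$$H^1(k,V)=\{z\in K^*/K^{*2}\ |\ \Nm(z)\in k^{*2}\}\cong K^*/k^*K^{*2},$$
and $\Omega$ is the $V$-torsor of class $\delta$. If $\Nm(z)$ is a square, the local Tate pairing on $H^1(k_v,V)$ is $\langle z,z'\rangle_v=\sum_{\mathfrak p|v}(z,z')_{\mathfrak p}$.

For $I\subset\{1,\dots,r\}$, let $\delta_I\in K^*$ have components $\delta_i$ for $i\in I$ and $1$ otherwise. We define
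$$B:=\{\delta_I\ |\ \Nm(\delta_I)\in k^{*2}\}\subset H^1(k,V).$$
Let $L_0$ be the field generated by $\Delta$ and by the components of the elements of $\Omega$. A prime $\mathfrak p$ of $K$ is called \emph{inert} if $\delta$ is not a square in $K_{\mathfrak p}$.

\subsection{An even number of variables}\label{sec:even}
Consider a smooth pencil in $2g+2$ variables, and let $Y$ be its variety of isotropic subspaces of dimension $g$. The rulings of the quadrics form a double cover $C\to\P^1$, given by the square root of the signed discriminant. For $P\in C$ and $\Lambda\in Y$, there is a unique member $\Gamma_P$ of the ruling $P$ containing $\Lambda$. It meets the base locus in $\Lambda\cup\Lambda_P$.

By \cite[Theorem 1.1 and \S2.2]{wang}, the variety $Y$ is a $k$-torsor under the Jacobian of $C$, and the composite of the involutions $\Lambda\mapsto\Lambda_{P'}$ and $\Lambda\mapsto\Lambda_P$ is the translation by $P-P'$. At a Weierstrass point, the involution is the reflection in the vertex of the corresponding cone. Hence the $2$-torsion acts by even sign changes of the diagonal coordinates.

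\begin{lemma}\label{lem:plucker}
The Plücker bundle $\OO_Y(1)$ is numerically equivalent to $4\Theta$.
\end{lemma}
\begin{proof}
This is classical, and we recall the argument. Smooth pencils form a connected family, and a very general hyperelliptic Jacobian has Néron--Severi group $\mathbb{Z}\Theta$. So it suffices to show that the Abel--Jacobi curve $P\mapsto\Lambda_P$ has degree $4g$.

The bundle $\Lambda^\perp/\Lambda$ on $\P^1$ has rank $2$ and degree $-g$. In its pullback to $C$, the line $\Gamma_P/\Lambda$ meets its conjugate transversally at $2g+2$ points, so it has degree $-(2g+1)$. Restricting the pencil to $\Gamma_P$ identifies $(\Gamma_P/\Lambda)\otimes(\Gamma_P/\Lambda_P)$ with the pullback of $\OO(-1)$. Thus $\Gamma_P/\Lambda_P$ has degree $2g-1$, and $\Lambda_P$ has degree $-4g$.
\end{proof}

\subsection{The Selmer groups}\label{sec:selmer}
A polynomial $h$ of given odd degree $e=2m+1$ is \emph{admissible} if $fh$ is separable. Suppose again that $N=d=2s+3$. For $c\in k^*$, let $A_c$ be the Jacobian of
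$$C_c:\ y^2=c\,f(t)h(t).$$
Its $2$-torsion is the orthogonal sum $M=V\oplus V'$, where $V'$ is the module of even sets of roots of $h$. It does not depend on $c$. We write $x=(x^f,x^h)$ for a class or a cocycle with values in $M$, and we regard $H^1(k,V)$ as a subgroup of $H^1(k,M)$. Let $\L_{c,v}\subset H^1(k_v,M)$ be the Kummer image of $A_c(k_v)$, and let $\Sel(A_c)$ be the $2$-Selmer group. We use the following standard facts.

\begin{enumerate}
\item[(S1)] The $V$-component of the Kummer class of a divisor $\sum n_PP$ of degree $0$ is $\prod(t_P-\theta)^{n_P}$ modulo scalars \cite{poonen_schaefer}. The hyperelliptic class $H$ contributes a square.
\item[(S2)] The group $\L_{c,v}$ is its own orthogonal complement.
\item[(S3)] Let $v\nmid2\infty$. If $k_v(\sqrt c)/k_v$ is unramified and the Néron model of $A_1$ has connected fiber at $v$, then $\L_{c,v}=H^1_{\rm ur}(k_v,M)$. If $k_v(\sqrt c)/k_v$ is ramified and $A_1$ has good reduction, then $\L_{c,v}\cap H^1_{\rm ur}(k_v,M)=0$. See \cite[\S2]{morgan} for this and for (S2).
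\item[(S4)] As $d$ is odd, $C_c$ has a divisor of degree $1$. So every point of $A_c$ over a field containing $k$ comes from a divisor over that field. Also, the Cassels--Tate pairing $\CT_c$ on $\Sha(A_c)$ is alternating \cite{poonen_stoll}. Its kernel is the maximal divisible subgroup.
\end{enumerate}
We also write $\CT_c$ for the induced pairing on $\Sel(A_c)$.

\section{The auxiliary pencil}\label{sec:aux}

In this section we construct the torsors that map to $F=F_s(X)$, and we compute the pullbacks of certain Brauer classes.

\subsection{The map $\rho$}
Here $N\geq 2s+3$ is arbitrary. Let $h=\sum h_jt^j$ have degree $e=2m+1$. In variables $\lambda_0,\dots,\lambda_m,\mu_1,\dots,\mu_m$, put
$$R_t(\lambda,\mu)=\sum_{j=0}^m(h_{2j}+th_{2j+1})\lambda_j^2+2\sum_{j=1}^m\mu_j(\lambda_j-t\lambda_{j-1}).$$
The space $\Lambda_0=\{\lambda=0\}$ is isotropic of dimension $m$. The quotient $\Lambda_0^\perp/\Lambda_0$ is spanned by $\lambda=(1,t,\dots,t^m)$, where $R_t$ takes the value $h(t)$. Thus $\det R_t=(-1)^mh(t)$.

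For admissible $h$, the pencil $Q_t\perp -cR_t$ defines a smooth variety $X_{h,c}$. Let
$$\rho:F_{s+m+1}(X_{h,c})\tto F$$
send $\Lambda$ to the projection of $\Lambda\cap\{\lambda=0\}$ to $U$. This map is defined where $\lambda:\Lambda\to k^{m+1}$ is onto and $\Lambda\cap\Lambda_0=0$. Over $k(\sqrt c)$, rescaling $(\lambda,\mu)$ identifies $X_{h,c}$ with $X_{h,1}$, compatibly with $\rho$.

Let $W$ be a point of $F$ over a field containing $k$. No vertex of a cone of the pencil lies on $X$. So $Q_t$ induces a surjection $U\otimes\OO_{\P^1}\to W^*\otimes\OO_{\P^1}(1)$, whose kernel we call $W^\perp$. The bundle $\N_W=W^\perp/W$ has rank $N-2s$ and degree $-s$. It carries a quadratic form with values in $\OO(1)$, of corank one over $\Delta$ and nondegenerate elsewhere.

\begin{lemma}\label{lem:lift}
Let $m\geq s+1$. For general $\x\in H^0(W^\perp(m))$, the polynomial $h=Q_t(\x(t))$ is admissible of degree $e$. Whenever it is so, there is a point $\Lambda(W,\x)$ of $F_{s+m+1}(X_{h,1})$, depending algebraically on $\x$, at which $\rho$ is defined and equal to $W$.
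\end{lemma}
\begin{proof}
The bundle $W^\perp$ is a sum of line bundles of degree at least $-s$, so the sections of $W^\perp(m)$ generate $1$-jets. Vanishing of $h$ at a given point of $\P^1$ is a proper condition on $\x$. A double zero at a given point outside $\Delta$ has codimension at least $2$. This proves the first claim.

Write $\x=\sum\x_jt^j$ and $\x(\lambda)=\sum\x_j\lambda_j$. For $z\in W$, consider
$$Q_t(z,\x(\lambda))\qquad\text{and}\qquad \tfrac12\big(Q_t(\x(\lambda))-R_t(\lambda,0)\big).$$
These are forms in $\lambda$, of degree at most $1$ in $t$, that vanish at $(1,t,\dots,t^m)$. Give $\lambda_j$ weight $j$ and $t$ weight $1$. Two of their monomials of equal weight differ by a combination of the $\lambda_j-t\lambda_{j-1}$ with coefficients independent of $t$. Hence the two forms equal $\sum\psi_j(z)(\lambda_j-t\lambda_{j-1})$ and $\sum\psi'_j(\lambda)(\lambda_j-t\lambda_{j-1})$, with $\psi$ and $\psi'$ linear. The space
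$$\Lambda(W,\x)=\{(z+\x(\lambda),\ \lambda,\ \psi(z)+\psi'(\lambda))\}$$
is then isotropic and has the required properties.
\end{proof}

\subsection{The torsors $Y_c$}
From here until Section \ref{sec:general}, we assume $N=d=2s+3$. Put $Y_c=F_{s+m+1}(X_{h,c})$. The signed discriminant of $Q_t\perp-cR_t$ is $cfh$ up to a square, so $Y_c$ is a torsor under $A_c$.

The spaces $\Pi_\omega\oplus\Pi'$, with $\Pi'$ isotropic of dimension $m$ for the pencil $R_t$, form a Galois-stable orbit of $M$ in $Y_c$. Since $\Pi'=\Lambda_0$ is rational, $Y_c$ is the $2$-covering of class
$$a:=(\delta,0)\in H^1(k,M).$$
Its Kummer variety is the quotient by $(\lambda,\mu)\mapsto(-\lambda,-\mu)$, through which $\rho$ factors.

\subsection{The Brauer classes}
The map $\rho$ extends outside codimension $2$. So we can pull back line bundles and, by purity, Brauer classes.

\begin{proposition}\label{prop:brauer}
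There are classes $\beta_b\in\Br_1(F)$, for $b\in B$, with the following property. For all $h$ and $c$, the image of $\rho^*\beta_b$ in $H^1(k,\Pic\bar Y_c)$ is the image of $b$ under $V\subset A_c=\Pic^0Y_c$. We can take $\beta_1=\beta_\delta=0$.
\end{proposition}
\begin{proof}
The incidence correspondence between $X$ and $F$ sends $\Pi_\omega$ to a class $E_\omega\in\Pic\bar F$. As $F$ is Fano, this operation factors through the cohomology class of $\Pi_\omega$.

We first show that $\rho^*E_\omega\equiv\Theta$. The map $\rho$ is $V$-equivariant, and $V$ acts on $Y_c$ by translations. So the numerical class $\Theta'$ of $\rho^*E_\omega$ does not depend on $\omega$. The quotient $\bar X/V$ is a projective space and $X$ has degree $4$. Hence $\sum\Pi_\omega$ is $2^{d-3}$ times the class of a linear section. It follows that $\sum E_\omega=\OO_F(2^{d-3})$ and $\rho^*\OO_F(1)\equiv4\Theta'$.

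The Plücker coordinates of $\rho(\Lambda)$ are linear in those of $\Lambda$. By Lemma \ref{lem:plucker}, both $\Theta'$ and $\Theta-\Theta'$ are therefore nef, so each is zero or the class of an effective divisor. We have $\Theta'\neq0$: indeed $V$ has no fixed point on $\bar F$, so $\rho$ is not constant. The theta divisor of a Jacobian is integral, and thus $\Theta'=\Theta$. Consequently
\begin{equation}\label{eq:pullback}
\rho^*(E_\omega-E_{\omega'})=\{\alpha\in\Delta\ |\ \omega_\alpha\neq\omega'_\alpha\}\in V\subset\Pic^0\bar Y_c .
\end{equation}

Consider the $G$-lattice $\mathbb{Z}^d$ generated by symbols $[\alpha,z]=-[\alpha,-z]$, where $\alpha\in\Delta$ and $z^2=\delta_\alpha$. Put $\varpi_\omega=\frac12\sum_\alpha[\alpha,\omega_\alpha]$. The differences $\varpi_\omega-\varpi_{\omega'}$ generate the root lattice $D_d$. By \cite[Chapter 3]{reid}, two $s$-planes of $X$ meeting in a $j$-plane have intersection number $(-1)^j(\lfloor j/2\rfloor+1)$. This gives
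$$(\Pi_\omega-\Pi_{\omega'})^2=(-1)^s\,|\varpi_\omega-\varpi_{\omega'}|^2 .$$
The primitive cohomology of $X$ is a nondegenerate lattice of rank $d$. Hence $\varpi_\omega-\varpi_{\omega'}\mapsto E_\omega-E_{\omega'}$ defines a $G$-homomorphism $D_d\to\Pic\bar F$. By \eqref{eq:pullback}, its composite with $\rho^*$ is the reduction $D_d\to V$ modulo $2$.

For $b=\delta_I\in B$, let $\varpi_I$ be the part of $\varpi_\omega$ supported on the roots of the factors in $I$. The cocycle $\sigma\mapsto\sigma\varpi_I-\varpi_I$ reduces modulo $2$ to the Kummer cocycle of $b$. In particular it takes values in $D_d$. Its class in $H^1(k,\Pic\bar F)$ lifts to an element $\beta_b\in\Br_1(F)$, since $H^3(k,\mathbb{G}_m)=0$. For $b=\delta$ the resulting cocycle is the coboundary of $E_\omega$.
\end{proof}

Let $F(\Ad)^B$ be the set of adelic points orthogonal to all the $\beta_b$. It contains $F(\Ad)^{\Br}$. We will prove Theorems \ref{th:divisible} and \ref{th:approx} with $F(\Ad)^B$ in place of $F(\Ad)^{\Br}$.

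In view of Proposition \ref{prop:brauer}, two results of Manin (\cite{manin}, see also \cite[\S6.2]{skorobogatov}) read as follows. For $\Lambda\in Y_c(k_v)$ and a point $P\in A_c(k_v)$ with Kummer class $x$, we have
\begin{equation}\label{eq:manin_local}
\inv_v\rho^*\beta_b(\Lambda+P)-\inv_v\rho^*\beta_b(\Lambda)=\langle b,x^f\rangle_v .
\end{equation}
If $a,b\in\Sel(A_c)$, then for every adelic point $(\Lambda_v)$ of $Y_c$ we have
\begin{equation}\label{eq:manin_global}
\CT_c(a,b)=\sum_v\inv_v\rho^*\beta_b(\Lambda_v).
\end{equation}

\section{The choice of the polynomial $h$}\label{sec:h}

We start with an approximation lemma. An element of $(K\otimes k_v)^*$ is a \emph{norm} if it has the form $z_1^2-\delta z_2^2$.

\begin{lemma}\label{lem:norm}
Let $S$ be a finite set of places containing those above $2\infty$ and those where $\delta$ is not a unit, and let $v_0\notin S$. Let $u\in K^*$ be a norm at all places outside $S$. For $v\in S$, let $z_v$ be $u$ times a norm. Then there is $z\in K^*$ arbitrarily close to the $z_v$ which, outside $S\cup\{v_0\}$, is integral and is a unit at the inert primes.
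\end{lemma}
\begin{proof}
Add to $S$ the places $v\neq v_0$ where $u$ is not a unit, with $z_v=1$. Write $z_v=u(z_{1,v}^2-\delta z_{2,v}^2)$. By strong approximation, choose $z_1\in K^*$ and then $z_2\in K$ close to these local elements, and integral and coprime outside $S\cup\{v_0\}$. The form $z_1^2-\delta z_2^2$ is anisotropic modulo an inert prime outside $S$. So $z=u(z_1^2-\delta z_2^2)$ works.
\end{proof}

Fix $(W_v)\in F(\Ad)^B$. By Hasse--Minkowski, the nondegenerate part of $Q_\theta$ is the sum of $s$ hyperbolic planes and a form $u\langle1,-\delta\rangle$, with $u\in K^*$. By Witt cancellation, this binary form is the nondegenerate part of the fiber of $\N_{W_v}$ at $\theta$.

Let $e=2m+1$ be the least prime with $m\geq(d+2)^2$. For $d=5$ we get $e=101$, and the curves $C_c$ have genus $52$. Let $S_0$ be a finite set of places containing those above $2\infty$. We choose it so that, for $v\notin S_0$:
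\begin{itemize}
\item $f$ is integral, and $\operatorname{disc}f$, $\delta$ and $u$ are units;
\item the classes $\beta_b$ vanish on $F(k_v)$;
\item the residue field $\F_v$ is large in terms of $d$ and $e$.
\end{itemize}
For $\alpha\in\Delta$, put $\mathbf{e}_\alpha=\Delta\setminus\{\alpha\}\in V$. Given $h$, we write
$$T=\Sel(A_1),\qquad T_0=T\cap H^1(k,V).$$

\begin{proposition}\label{prop:h}
There is an admissible $h\in k[t]$ of degree $e$ with the following properties.
\begin{enumerate}
\item The Galois group of $h$ is $\mathfrak S_e$. At some place $w\notin S_0$ split in $L_0$, the polynomial $h$ is integral with unit leading coefficient, and $\operatorname{disc}(fh)$ has valuation $1$.
\item We have $a\in T_0\subset B$.
\item If $c$ is a square at the places of $S_0$, if $b\in B$ and if $a,b\in\Sel(A_c)$, then $\CT_c(a,b)=0$.
\item There are $y_j\in T$ and $\tau_j\in\Gal(\bar k/L_0)$, indexed by $j\in\Delta\sqcup\{*\}$, such that
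$$y_\alpha^f(\tau_\alpha)=\mathbf{e}_\alpha,\qquad y_*^f(\tau_*)\neq0,\qquad y_j^f(\tau_{j'})=0\ \text{ for }j\neq j'.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We will take $h=fl^2+pq$, where $p=\prod_jp_j$ is a product of $d+1$ monic polynomials of degree $d+1$.

\emph{Step 1: local choices.}
For $v\in S_0$, Lemma \ref{lem:lift} gives an admissible $h_v=Q_t(\x_v(t))$ and a point above $W_v$. The value $h_v(\theta)$ is $u$ times a norm. Choose three places $w,w',v_0\notin S_0$ that split in $L_0$, and put $S=S_0\cup\{w,w'\}$. Choose $h_w$ as in (1), and choose $h_{w'}$ irreducible. At $w$ and $w'$ every invertible element is a norm.

For $v\in S$, let each $p_{j,v}$ be a product of $(d+1)/2$ factors
$$(t-t_0)^2-t_1^2f(t_0)h_v(t_0).$$
Here the $t_0\in k_v$ are all distinct and are not roots of $fh_v$, and $t_1\neq0$ is small. Then $p_v=\prod_j p_{j,v}$ is separable and prime to $fh_v$. Moreover $p_{j,v}(\theta)$ is a square, and $fh_v$ is a square modulo $p_v$. So we can write $h_v=fl_v^2+p_vq_v$ with $\deg l_v<(d+1)^2$ and $\deg q_v\leq e-(d+1)^2$. The value $q_v(\theta)$ is $u$ times a norm.

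\emph{Step 2: the polynomials $p_j$.}
Finitely many classes $x\in H^1(k,V)\setminus B$ are unramified outside $S\cup\{v_0\}$. Each of them has a component $x_i$ that differs from $1$ and from $\delta_i$ modulo squares. By Chebotarev's theorem, there is a prime $\mathfrak p_x$ of $K_i$ where $\delta$ is a square and $x$ is not. Choose also places $v_j$ split in $L_0$, each with an extension to $\bar k$. The primes of $K$ above $v_j$ then correspond to the elements of $\Delta$. We take all these auxiliary places of $k$ distinct and outside $S\cup\{v_0\}$.

We apply Lemma \ref{lem:norm} with $1$ in place of $u$, after adding the auxiliary places to $S$. It gives elements $z_j$ close to $p_{j,v}(\theta)$ for $v\in S$. We require them to be units above the auxiliary places, with these exceptions:
\begin{itemize}
\item $z_\alpha$ has valuation $1$ at the prime $\alpha$ above $v_\alpha$;
\item $z_*$ has valuation $1$ at one prime above $v_*$ and at every $\mathfrak p_x$.
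\end{itemize}
By strong approximation for the one remaining coefficient, there is a monic $p_j$ of degree $d+1$ with $p_j(\theta)=z_j$, close to the $p_{j,v}$ and integral outside $S\cup\{v_0\}$.

\emph{Step 3: the polynomials $l$ and $q$.}
Choose $l$ close to the $l_v$ and integral outside $S\cup\{v_0\}$. Write $q=q_0+fq_1$ with $\deg q_0<d$. Lemma \ref{lem:norm} provides $q_0(\theta)$ close to the $q_v(\theta)$. The polynomial $q_1$ ranges over an affine space of dimension
$$e-(d+1)^2-d+1\geq m+d+5 .$$

Over the ring of $S\cup\{v_0\}$-integers, let $Z$ be the locus of those $q_1$ for which $h$ is geometrically a divisor of $f$ times a square. It is closed, being the preimage of a finite union of cones over images of projective spaces. Its fibers have dimension at most $m+1$, and at most $2^d|\F_v|^{m+1}$ points over $\F_v$. So its complement has integral points at all $v\notin S\cup\{v_0\}$. The complement of a closed set of codimension at least $2$ in affine space satisfies strong approximation off $v_0$ \cite[Lemma 1.8]{harpaz_wittenberg}. We use this to choose $q_1$.

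We now have $h$ arbitrarily close to the $h_v$ for $v\in S$. At every $v\notin S\cup\{v_0\}$ it is integral, and:
\begin{enumerate}
\item[(i)] $h(\theta)=p(\theta)q(\theta)$ is a unit at the inert primes above $v$;
\item[(ii)] modulo $v$, it has a root of odd multiplicity that is not a root of $f$.
\end{enumerate}

\emph{Step 4: properties (1), (3) and (4).}
The Galois group of $h$ is transitive of prime degree and contains a transposition. This gives (1).

The varieties $Y_1$ form a smooth family as $h$ varies. By the implicit function theorem, for $v\in S_0$ there is a point of $Y_1(k_v)$ whose image is close to $W_v$. The same holds for $Y_c$ if $c$ is a square at $v$. As $\beta_b$ vanishes outside $S_0$, formula \eqref{eq:manin_global} gives (3).

The equations $p_j=0$ and $y=fl$ define a divisor $D_j$ on $C_1$. Let $y_j\in T$ be the class of $D_j-\frac{d+1}2H$. By (S1), we have $y_j^f=p_j(\theta)$. Let $\tau_j$ lift a generator of tame inertia at $v_j$. Then (4) holds.

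\emph{Step 5: $a\in T$.}
We have seen that $Y_1(k_v)\neq\emptyset$ for $v\in S_0$. The class $a$ is trivial at $w$, $w'$ and $v_0$. At any other $v$ it suffices, by (S2), to show that $a$ is orthogonal to $\L_{1,v}$. By (S1), this follows if
$$\sum_{\mathfrak P}(\delta,t_P-\theta)_{\mathfrak P}=0$$
for every finite extension $E/k_v$ and every affine point $P\in C_1(E)$ with $y\neq0$. The sum runs over the factors of $K\otimes E$.

If $t_P$ is not integral, the sum is $(\Nm\delta,t_P)_E=0$. Suppose that $t_P$ is integral. A nonzero term requires that $\delta$ is not a square at $\mathfrak P$ and that $t_P-\theta$ has odd valuation there. Then $f(t_P)$ has odd valuation, while $h(t_P)\equiv h(\theta)$ is a unit by (i). This is impossible, as $f(t_P)h(t_P)$ is a square.

\emph{Step 6: $T_0\subset B$.}
Let $x\in T_0$ and $v\notin S\cup\{v_0\}$. By (ii), the reduction of $h$ and the irreducible factors of the reduction of $f$ are independent modulo squares in $\bar\F_v(t)$. Since $\F_v$ is large, Weil's bound shows that their quadratic characters take every combination of values at points of $\F_v$. By Hensel's lemma and (S1), the projection of $\L_{1,v}$ to $H^1(k_v,V)$ contains all unramified classes.

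The class $x$ is orthogonal to this projection, so it is unramified at $v$. If $x\notin B$, it is one of the classes of Step 2. At the place below $\mathfrak p_x$ we then have $\langle x,y_*^f\rangle=1$, which contradicts (S2).
\end{proof}

\section{The quadratic twist}\label{sec:twist}

In this section we prove Theorem \ref{th:divisible}. If $\delta$ is a square, then some $\Pi_\omega$ is rational and $F(k)\neq\emptyset$. So we assume $a\neq0$, and we fix $h$ as in Proposition \ref{prop:h}.

\subsection{The cochains $\gamma$}
We represent the elements of $T$ by cocycles, in a linear way. For $b\in T_0$ we use a Kummer cocycle with values in $V$, which factors through $\Gal(L_0/k)$. For $x,y\in T$, the class $x\cup y\in\Br(k)[2]$ is locally trivial by (S2), hence trivial. So there are cochains $\gamma_{x,y}:G\to\F_2$, bilinear in $x$ and $y$, such that
\begin{equation}\label{eq:gamma}
\gamma_{x,y}(\sigma\tau)=\gamma_{x,y}(\sigma)+\gamma_{x,y}(\tau)+\langle x(\sigma),\sigma y(\tau)\rangle .
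\end{equation}

These cochains factor through a finite Galois extension containing $L_0$ and the roots of $h$. Let $S_1\supset S_0\cup\{w\}$ be a finite set containing the places that ramify in it and the bad places of $A_1$. Let $k_1$ be the maximal multiquadratic extension of $k$ unramified outside $S_1$. Let $L$ be the compositum of these two extensions. From now on we work in $\Gal(L/k)$.

Let $\sigma_0$ lift a generator of tame inertia at $w$. It fixes $L_0$ and acts as a transposition on the roots of $h$. At $w$, the curve $C_1$ has a regular model with irreducible nodal fiber. So the Néron model of $A_1$ has connected fiber, and (S3) applies. In particular $y^f(\sigma_0)=0$ for all $y\in T$.

Let $\eps\in\{0,1\}$. We say that $\sigma$ has \emph{type $\eps$} if it fixes $\Delta$ pointwise and agrees with $\sigma_0^\eps$ on $k_1$. We then have an evaluation map
$$\operatorname{ev}_\sigma:T\longrightarrow M/(\sigma-1)M=V\oplus V'/(\sigma-1)V' .$$
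For $x$ in its kernel $T^\sigma$, choose $m_x\in M$ with $x(\sigma)=(\sigma-1)m_x$. Let $V_0\subset V$ consist of the subsets that meet every $G$-orbit of $\Delta$ in an even number of points. It contains $(\eta-1)V$ for all $\eta\in G$, and its orthogonal complement is $V^G$.

\subsection{The effect of one prime}
Part (1) of the next lemma adapts the variation formula of \cite[\S3]{morgan}.

\begin{lemma}\label{lem:twist}
There is a bilinear form $\Psi_\eps$ on $T$ with the following property. For every $\sigma$ of type $\eps$ there is $c\in k^*$, a square at the places of $S_0$, such that:
\begin{enumerate}
\item $T^\sigma\subset\Sel(A_c)$, and for $x,y\in T^\sigma$ we have
$$\CT_c(x,y)=\Psi_\eps(x,y)+\gamma_{x,y}(\sigma)+\langle m_x,y(\sigma)\rangle;$$
\item if the image of $\operatorname{ev}_\sigma$ contains $V_0\oplus V'/(\sigma-1)V'$, then $\Sel(A_c)$ is generated by $T^\sigma$ and the Kummer image of $A_c(k)[2]$.
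\end{enumerate}
\end{lemma}

\begin{proof}
Choose a place $v_1\notin S_1$ with Frobenius element $\sigma$. We want $c$ to be a square on $S_1\setminus\{w\}$, to have odd valuation exactly at $v_1$, and to be a nonsquare at $w$ exactly when $\eps=1$. By global duality for $\mu_2$, such a $c$ exists provided that every quadratic character unramified outside $S_1$ takes the same value on $\sigma$ and $\sigma_0^\eps$. This holds by assumption. Let $\chi$ be the character of $k(\sqrt c)$.

By (S3), we have $\L_{c,v}=\L_{1,v}$ for $v\neq v_1$, while $\L_{c,v_1}\cap\L_{1,v_1}=0$. Thus $T^\sigma$ is the group of classes in $\Sel(A_c)$ that are unramified at $v_1$.

We use the Weil pairing definition of the Cassels--Tate pairing \cite[\S12.2]{poonen_stoll}. Lift $x$ to a cochain $\tilde x$ with values in $A_1[4]$, and write $d\tilde x\cup y=d\zeta$ with $\zeta\in C^2(G,\bar k^*)$. At each $v$, lift $x$ to a local cocycle $\tilde x_v$ with values in $A_1[4]$ that is trivial in $H^1(k_v,A_1)$. Then
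$$\CT_1(x,y)=\sum_v\inv_v\big((\tilde x_v-\tilde x)\cup y-\zeta\big).$$
The module $A_c[4]$ is $A_1[4]$ twisted by $\chi$. For the twisted action, the coboundary of $\tilde x$ is $d\tilde x+\chi\cup x$. So for $A_c$ we can keep $\tilde x$ and replace $\zeta$ by $\zeta+\chi\cup\gamma_{x,y}$. Denoting the new local lifts by $\tilde x_v^c$, we obtain
$$\CT_c(x,y)-\CT_1(x,y)=\sum_v\inv_v\big((\tilde x^c_v-\tilde x_v)\cup y+\chi\cup\gamma_{x,y}\big).$$
By (S2), each term is independent of the local lifts, hence bilinear.

On $S_1\setminus\{w\}$ the terms vanish, since $\chi$ is trivial there. Outside $S_1\cup\{v_1\}$ they vanish, since all the cochains in them are unramified. The term at $w$ is defined for all $x,y\in T$ and depends only on $\eps$. We define $\Psi_\eps$ as its sum with $\CT_1$.

At $v_1$ the cocycle $x$ is the coboundary of $m_x$. We take for $\tilde x_v$ and $\tilde x_v^c$ the two coboundaries of one half of $m_x$. They differ by $\chi\cup m_x$. The term is then the cup product of the ramified character $\chi$ with the unramified character $m_x\cup y+\gamma_{x,y}$. Its invariant is the value of the latter at $\sigma$. This proves (1).

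For (2), let $x\in\Sel(A_c)$, and let $\tau$ generate tame inertia at $v_1$, so that $x(\tau)\in M^\sigma$. For every $y\in T$, reciprocity gives
$$0=\langle x,y\rangle_{v_1}=\langle x(\tau),y(\sigma)\rangle .$$
Hence $x(\tau)\in V^G\subset A_c(k)[2]$. Now $\tau$ acts as $-1$ on $A_c[4]$. So the Kummer class of the point $x(\tau)$ takes the value $x(\tau)$ at $\tau$. Subtracting this class from $x$ leaves a class unramified at $v_1$, which lies in $T^\sigma$.
\end{proof}

\subsection{The perfect subgroup}
The next lemma lets us move $\sigma$ without changing anything attached to $f$. Let $\mathcal P$ be the last term of the derived series of $\Gal(L/k(\Delta))$.

\begin{lemma}\label{lem:perfect}
\begin{enumerate}
\item Multiplying $\sigma$ by an element of $\mathcal P$ preserves its type, the values $y^f(\sigma)$, and the values $\gamma_{b,y}(\sigma)$ for $b\in T_0$ and $y\in T$.
\item The map $\sigma\mapsto(y\mapsto y^h(\sigma),\ \sigma)$ sends $\mathcal P$ onto $\Hom(T/T_0,V')\rtimes\mathfrak A_e$.
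\item For every alternating form $\Xi$ on $T/T_0$ there is $\tau\in\mathcal P$, acting trivially on $M$, such that $y(\tau)=0$ and $\gamma_{x,y}(\tau)=\Xi(x,y)$ for all $x,y\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=b\in T_0$, relation \eqref{eq:gamma} involves only $y^f$. So the actions on $\Delta$ and $k_1$, the cocycles $y^f$ and the cochains $\gamma_{b,y}$ together define a homomorphism from $\Gal(L/k)$ to a finite group. The image of $\Gal(L/k(\Delta))$ is a $2$-group, so $\mathcal P$ lies in the kernel. This is (1).

As $e$ is odd, $V'$ is an absolutely simple $\mathfrak S_e$-module and $\F_2^e=V'\oplus\F_2$. Shapiro's lemma then gives $H^1(\mathfrak S_e,V')=0$. The image of $\Gal(L/k)$ in $\Hom(T/T_0,V')\rtimes\mathfrak S_e$ meets the first factor in a submodule, which has the form $\Hom(T/T',V')$. For $y\in T'$, the class $y^h$ is inflated from $\mathfrak S_e$, hence zero. So $T'=T_0$, and $\Gal(L/k)$ maps onto the semidirect product.

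The image of $\Gal(L/k(\Delta))$ is normal and contains that of $\sigma_0$, which lies over a transposition. It is therefore the whole group. The derived subgroup of this group is $\Hom(T/T_0,V')\rtimes\mathfrak A_e$, which is perfect. This proves (2).

Let $\xi,\xi'$ be linear forms on $T/T_0$, and let $n,n'\in V'$ satisfy $\langle n,n'\rangle=1$. By (1) and (2), there are $\tau,\tau'\in\mathcal P$ acting trivially on $M$ with $y(\tau)=\xi(y)n$ and $y(\tau')=\xi'(y)n'$. Every $y$ vanishes on their commutator. By \eqref{eq:gamma}, the cochain $\gamma_{x,y}$ takes the value $\xi(x)\xi'(y)+\xi'(x)\xi(y)$ there. Products of such commutators give (3).
\end{proof}

\subsection{The choice of $\sigma$}

\begin{proposition}\label{prop:sigma}
There is $c\in k^*$ such that $a\in\Sel(A_c)$ and the kernel of $\CT_c$ on $\Sel(A_c)$ is generated by $a$ and the Kummer image of $A_c(k)[2]$.
\end{proposition}

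\begin{proof}
Take $\eps=1$ if $\dim T-\dim V_0$ is even, and $\eps=0$ otherwise. We construct an element of type $\eps$ in three steps.

\emph{Step 1: the pairing with $T_0$.}
For each $i$, choose a root $\alpha_i$ in the orbit corresponding to $K_i$. For $\alpha\neq\alpha_i$ in this orbit, choose $\eta_\alpha\in G$ sending $\alpha$ to $\alpha_i$. Choose $\eta_{\alpha_i}$ fixing $\alpha_i$ and, if $\delta_i$ is not a square, negating the square roots of $\delta_{\alpha_i}$. Put
$$\kappa_\alpha=\eta_\alpha\tau_\alpha\eta_\alpha^{-1}\tau_\alpha^{-1}\in\Gal(L/L_0).$$
For $b\in T_0$ and $y\in T$, both $y^f$ and $\gamma_{b,y}$ are homomorphisms on $\Gal(L/L_0)$. The cocycle relation and \eqref{eq:gamma} give
$$y^f(\kappa_\alpha)=(\eta_\alpha-1)\,y^f(\tau_\alpha)\in V_0,\qquad
\gamma_{b,y}(\kappa_\alpha)=\langle b(\eta_\alpha),\eta_\alpha y^f(\tau_\alpha)\rangle .$$
Both vanish for $y=y_j$ with $j\neq\alpha$. For $\alpha\neq\alpha_i$ we have $y^f_\alpha(\kappa_\alpha)=\{\alpha,\alpha_i\}$. For $\alpha=\alpha_i$ we have $y^f_\alpha(\kappa_\alpha)=0$ and $\gamma_{b,y_\alpha}(\kappa_\alpha)=\xi_i(b)$, where $\xi_i(b)=1$ exactly when the component $b_i$ is not a square. Since $T_0\subset B$, the $\xi_i$ are linear forms that span the dual of $T_0$.

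For exponents $n_i\in\{0,1\}$, consider the element of type $\eps$
$$\sigma_1=\sigma_0^\eps\prod_{\alpha\notin\{\alpha_1,\dots,\alpha_r\}}\kappa_\alpha\ \prod_{i=1}^r\kappa_{\alpha_i}^{n_i}.$$
The map $y\mapsto y^f(\sigma_1)$ sends $T$ onto $V_0$. Its kernel $T_1$ contains $T_0$ and the classes $y_*,y_{\alpha_1},\dots,y_{\alpha_r}$. These classes are independent modulo $T_0$, by Proposition \ref{prop:h}(4). Hence
\begin{equation}\label{eq:dim}
\dim T_1/T_0\geq r+1>\dim T_0 .
\end{equation}

Define $\Phi(b,y)=\Psi_\eps(b,y)+\gamma_{b,y}(\sigma_1)$ on $T_0\times T_1$. Then $\Phi(\cdot,y_{\alpha_i})=\xi_i'+n_i\xi_i$, where $\xi'_i$ does not depend on the exponents. Select indices $i$ for which the $\xi_i$ form a basis. The determinant of the corresponding forms $\xi'_i+n_i\xi_i$ is a nonzero polynomial of degree at most $1$ in each $n_i$. So it is nonzero for some choice of the exponents. With this choice, the map $b\mapsto\Phi(b,\cdot)$ is injective.

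Put $\phi=\Phi(a,\cdot)\neq0$. Apply Lemma \ref{lem:twist}(1) to $\sigma_1$, with $m_a=0$. For $b\in T_0$ it gives $\phi(b)=\CT_c(a,b)$, which is zero by Proposition \ref{prop:h}(3). Thus $\phi$ is a form on $T_1/T_0$.

\emph{Step 2: the Selmer group.}
If $\eps=1$, consider the surjection $\phi:T_1/T_0\to\F_2$. If $\eps=0$, use \eqref{eq:dim} to choose a form $\phi'$ on $T_1/T_0$ that is not one of the $\Phi(b,\cdot)$, and consider the surjection $(\phi,\phi'):T_1/T_0\to\F_2^2$. In both cases, let $T_2\subset T_1$ be the kernel. Then $\dim T_2$ is odd, and the only $b\in T_0$ with $\Phi(b,T_2)=0$ are $0$ and $a$.

A permutation of the roots of $h$ with $3-\eps$ cycles has the sign of $\sigma_0^\eps$. Its space of coinvariants in $V'$ has dimension $2-\eps$. By Lemma \ref{lem:perfect}(2), some $\sigma_2\in\sigma_1\mathcal P$ acts by such a permutation, and is such that $y\mapsto y^h(\sigma_2)$ induces our surjection on $T_1/T_0$. Then $T^{\sigma_2}=T_2$, and the hypothesis of Lemma \ref{lem:twist}(2) holds.

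\emph{Step 3: the rest of the pairing.}
Let $\Xi_0$ be the form on $T_2$ given by Lemma \ref{lem:twist}(1) for $\sigma_2$. It is alternating by (S4). It agrees with $\Phi$ on $T_0\times T_2$, by Lemma \ref{lem:perfect}(1). So it descends to the even-dimensional space $E=T_2/\langle a\rangle$, where its kernel $E_0$ meets $T_0/\langle a\rangle$ trivially.

Choose a complement $E_1\supset T_0/\langle a\rangle$ of $E_0$. As $\dim E_0$ is even, there is a nondegenerate alternating form on $E/E_1$. Pull it back to $T_2/T_0$, and extend it to an alternating form $\Xi$ on $T/T_0$. Then $\Xi_0+\Xi$ is nondegenerate on $E$.

Take $\tau$ as in Lemma \ref{lem:perfect}(3) and put $\sigma=\sigma_2\tau$. This changes neither the action on $M$ nor the values of the cocycles, and it adds $\Xi(x,y)$ to $\gamma_{x,y}(\sigma_2)$. The element $c$ that Lemma \ref{lem:twist} attaches to $\sigma$ has the required properties.
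\end{proof}

\begin{proof}[Proof of Theorem \ref{th:divisible}]
Take $c$ as in Proposition \ref{prop:sigma}. The kernel of the restriction of $\CT_c$ to $\Sha(A_c)[2]$ is generated by $[Y_c]$. Write $\Sha(A_c)[2^\infty]=\Sha_{\rm div}\oplus\Sha'$, with $\Sha_{\rm div}$ divisible and $\Sha'$ finite. The same kernel equals
$$\Sha_{\rm div}[2]\oplus\big(\Sha'[2]\cap2\Sha'\big).$$
By (S4), the group $\Sha'$ is a sum of two isomorphic groups, so the second summand has even dimension. It is therefore zero, and $[Y_c]\in\Sha_{\rm div}$.
\end{proof}

\section{Weak approximation}\label{sec:approx}

In this section we prove Theorem \ref{th:approx}. As in \cite{salberger_skorobogatov}, we move a given rational point by means of zero-cycles on a conic bundle. Fix $W\in F(k)$. The ternary form on $\N_W$ defines a conic bundle $\Sigma\to\P^1$. Its singular fibers lie over $\Delta$ and are split by $\sqrt\delta$.

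\subsection{The local points}

\begin{lemma}\label{lem:common}
Let $W_v\in F(k_v)$. For all large $m$, there are sections $\x$ of $W^\perp(m)$ and $\x'$ of $W_v^\perp(m)$ over $k_v$ such that $Q_t(\x(t))=Q_t(\x'(t))$, and this polynomial is admissible of degree $2m+1$.
\end{lemma}
\begin{proof}
By Witt cancellation, $\N_W$ and $\N_{W_v}$ are lattices in the same ternary space over $k_v(t)$. At a closed point of $\{f=0\}$, each is the sum of a binary unimodular lattice and a lattice of rank one with discriminant of valuation $1$. By Springer's theorem on residue forms, their completions are isometric. The orthogonal group of a ternary form satisfies weak approximation. So we may assume that the two lattices agree at these points.

At any other point both lattices are unimodular, so their relative elementary divisors have exponents $(j,0,-j)$. The discriminant module of their intersection then has at most two generators. Thus the form is nonzero on every fiber of the bundle $\N'=\N_W\cap\N_{W_v}$. As in Lemma \ref{lem:lift}, a general section of $\N'(m)$ has an admissible value for large $m$. It lifts to both $W^\perp(m)$ and $W_v^\perp(m)$.
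\end{proof}

Let $(W_v)\in F(\Ad)^B$. Let $S\supset S_0$ be a finite set of places, outside which $\Sigma\to\P^1$ has good reduction. Fix $m\geq3s+2$ so that Lemma \ref{lem:common} holds for all $v\in S$, and put $n=d+2m+1$.

Let $\mathcal D$ be the variety of pairs $(\x,D)$, where $\x\in H^0(W^\perp(m))$ has admissible value $h$, and $D$ is an effective divisor of degree $n$ on the curve $C_1$ attached to $h$. It is smooth and geometrically irreducible. We define
$$\varrho:\mathcal D\tto F,\qquad(\x,D)\mapsto\rho\big(\Lambda(W,\x)+[D-\tfrac n2H]\big).$$
For $v\in S$, the points $\Lambda(W,\x)$ and $\Lambda(W_v,\x')$ given by Lemma \ref{lem:common} lie on the same torsor. Since $n$ exceeds the genus, their difference has the form $[D-\frac n2H]$. So there is a point $(\x_v,D_v)\in\mathcal D(k_v)$ at which $\varrho$ is defined and equal to $W_v$.

\begin{lemma}\label{lem:bundle}
The variety $\mathcal D$ is birational to a vector bundle over $\Sym^n\Sigma$, compatibly with the maps to $\Sym^n\P^1$.
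\end{lemma}
\begin{proof}
The binary form $\x^\perp\subset\N_W$ is generically Witt equivalent to $Q_t\perp-R_t$. So for generic $\x$ we can identify $C_1$ with the bisection of $\Sigma$ cut out by the linear form $Q_t(\x,\cdot)$. This gives a map $\mathcal D\tto\Sym^n\Sigma$ whose fibers are defined by linear conditions on $\x$.

The bisections form a linear system of dimension $3m+2-s\geq n$. Hence $n$ general points on a general member, which is irreducible, impose independent conditions. It follows that the image has dimension $2n$, so the map is dominant.
\end{proof}

We move the points $(\x_v,D_v)$ slightly, into an open set where this birational map is an isomorphism. We also arrange that $D_v$ lies over the roots of a monic separable polynomial $p_v$ of degree $n$, prime to $f$. It remains to approximate the $D_v$ by a $k$-point of $\Sym^n\Sigma$.

\subsection{The global zero-cycle}

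\begin{proof}[Proof of Theorem \ref{th:approx}]
For each $i$, let $\eps_i$ be the sum of the symbols $(\delta,p_v(\theta))_{\mathfrak p}$ over the primes $\mathfrak p$ of $K_i$ above $S$. If $b=\delta_I\in B$, then (S1) and \eqref{eq:manin_local} give
$$\sum_{i\in I}\eps_i=\sum_{v\in S}\big(\inv_v\beta_b(W_v)-\inv_v\beta_b(W)\big)=0 .$$
So $\Nm(\delta_i)\mapsto\eps_i$ defines a character of a subgroup of $k^*/k^{*2}$. By Chebotarev's theorem, there is a place $v_1\notin S$ where $\Nm(\delta_i)$ is a nonsquare exactly when $\eps_i=1$.

Let $p_{v_1}$ be monic, with $n$ distinct roots in $k_{v_1}$ whose valuations are negative and have odd sum. Its symbols at the primes of $K_i$ above $v_1$ add up to $\eps_i$. Thus, for every $i$, the symbols above $S'=S\cup\{v_1\}$ have sum zero. By class field theory, there is $u\in K^*$ that is a norm outside $S'$, and such that $p_v(\theta)/u$ is a norm for $v\in S'$.

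Let $v_0\notin S'$ split in $L_0$. By Lemma \ref{lem:norm} and strong approximation, there is a monic $p\in k[t]$ of degree $n$ close to the $p_v$ for $v\in S'$. Outside $S'\cup\{v_0\}$ it is integral, and $p(\theta)$ is a unit at the inert primes.

The fiber of $\Sigma$ over $k[t]/(p)$ has points close to $D_v$ above every $v\in S$. Above any other place, its reduction is smooth unless a root of $p$ is congruent to a root of $f$. This does not happen at $v_1$. Elsewhere it happens only at primes that are not inert, and then the reduction is a pair of rational lines. So the fiber has points everywhere locally.

Conics satisfy the Hasse principle and weak approximation. We thus get a $k$-point of $\Sym^n\Sigma$ close to the $D_v$. By Lemma \ref{lem:bundle}, it lifts to a $k$-point of $\mathcal D$ close to the $(\x_v,D_v)$. Its image under $\varrho$ is close to $W_v$ for all $v\in S$.
\end{proof}

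\section{The general case}\label{sec:general}

We now assume the finiteness hypothesis of Theorem \ref{th:main}. Adding an auxiliary pencil lowers $N-2s$ by one, and this allows an induction.

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Case $N=2s+3$.} Suppose that $F(\Ad)^B\neq\emptyset$. A finite divisible group is trivial, so the torsor $Y$ of Theorem \ref{th:divisible} has a $k$-point. By the Lang--Nishimura lemma, $F(k)\neq\emptyset$. By Section \ref{sec:approx}, the set $F(k)$ is dense in $F(\Ad)^B$, hence in $F(\Ad)^{\Br}$. If $B=\{1,\delta\}$, then $F(k)$ is dense in $F(\Ad)$, because $\beta_1=\beta_\delta=0$.

\emph{Case $N\geq2s+4$.} Let $(W_v)\in F(\Ad)$. The variety $F_{s+1}(X)$ is smooth and geometrically connected. So it has $k_v$-points for all $v$ outside a finite set $S$, which we may enlarge at will.

Take $m=s+1$. For $v\in S$, Lemma \ref{lem:lift} gives an admissible $h_v$ and a point above $W_v$. Choose an admissible $h\in k[t]$ close to the $h_v$, and put $F'=F_{s+m+1}(X_{h,1})$. For $v\in S$, the variety $F'$ has $k_v$-points whose images under $\rho$ are close to $W_v$. For $v\notin S$, it has the points $\Pi\oplus\Lambda_0$ with $\Pi\in F_{s+1}(X)(k_v)$. So it suffices to show that $F'(k)$ is dense in $F'(\Ad)$. Since
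$$(N+2m+1)-2(s+m+1)=N-2s-1,$$
this holds by induction on $N-2s$ when $N\geq2s+5$.

Let $N=2s+4$. Then $F'$ belongs to the first case, and we choose $h$ so that its group $B$ is as small as possible. Let $\delta'$ be the discriminant attached to $X_{h,1}$ in Section \ref{sec:odd}. Its component in $K$ is $z\,h(\theta)$, where $z\in K^*$ does not depend on $h$. We impose finitely many more open conditions on $h$, at distinct places outside $S$:
\begin{itemize}
\item at one place, $h$ is irreducible;
\item for each $i$, at some place split in $K$ where $z$ and $\operatorname{disc}f$ are units, $h(\theta)$ has valuation $1$ at one prime of $K_i$ and $0$ at all other primes of $K$ above that place.
\end{itemize}
The norms of the $r$ components of $z\,h(\theta)$ are then independent in $k^*/k^{*2}$. Let $I$ be a set of irreducible factors of $fh$ such that $\delta'_I$ has square norm. Passing to the complement, we may assume $h\notin I$, and then $I$ is empty. So the group $B$ of $F'$ is $\{1,\delta'\}$, and the first case concludes the proof.
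\end{proof}

\end{document}
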